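\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\AF}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sV}{\mathscr{V}}
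\newcommand{\sW}{\mathscr{W}}
\newcommand{\mot}{\mathfrak{m}}
\newcommand{\dr}{\mathfrak{dr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tipi}{2\pi\mathrm{i}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\can}{can}

\begin{document}

\title{Regularized integrals and the coaction on Euler integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abreu, Britto, Duhr, Gardi and Matthew conjectured that the coaction on multiple polylogarithms, applied term by term to the Laurent expansion of an Euler integral, resums to a finite formula built from Euler integrals and intersection numbers. We prove this conjecture for all real hyperplane arrangements, in every dimension. We prove the same formula, as an identity of motivic periods, for positive geometries of genus zero, and a version with de Rham periods in the second factor on an arbitrary variety. The proof writes the Laurent coefficients as regularized integrals over the faces of a manifold with log corners, in the sense of Dupont, Panzer and Pym, and uses virtual restriction to the boundary to lift these integrals to motivic periods.
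\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The beta integral
\[
B=\int_0^1x^{s_0}(1-x)^{s_1}\frac{\dd x}{x(1-x)}
\]
has the expansion
\[
B=\Big(\frac1{s_0}+\frac1{s_1}\Big)\exp\Big(\sum_{w\ge2}\frac{(-1)^w\zeta(w)}{w}\big(s_0^w+s_1^w-(s_0+s_1)^w\big)\Big).
\]
Its coefficients carry the coaction $\Delta$ on multiple polylogarithms \cite{Go}, whose second tensor factor is read modulo $\tipi$. Each $\zeta(w)$ is primitive for $\Delta$. The infinitely many coaction formulas, one for each coefficient, therefore add up to the single identity
\begin{equation}\label{eq:beta}
\Delta B=\frac{s_0s_1}{s_0+s_1}\,B\otimes B.
\end{equation}

Abreu, Britto, Duhr and Gardi \cite{ABDG} proposed that such a resummation is a general feature of hypergeometric and Feynman integrals. With Matthew \cite{ABDGM}, they gave a precise conjecture for the \defn{Euler integrals}
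\[
E(\Sigma,\omega)=\int_\Sigma f^s\,\omega,\qquad f^s=f_1^{s_1}\cdots f_N^{s_N},
\]
where the $f_b$ are rational functions and $\omega$ is a rational form. Suppose that twisted homology has a basis $\Sigma_1,\dots,\Sigma_r$ of positive geometries, with canonical forms $\Omega(\Sigma_q)$. Let $\varphi_1,\dots,\varphi_r$ be a basis of twisted cohomology, and let $C_{qp}=\langle\Omega(\Sigma_q),\varphi_p\rangle$ be the matrix of intersection numbers. Put $s=c\epsilon$ for a generic vector $c$, and suppose that the Laurent coefficients in $\epsilon$ are multiple polylogarithms. The conjecture says that applying $\Delta$ to each coefficient gives
\begin{equation}\label{eq:conj}
\Delta E(\Sigma,\omega)=\sum_{p,q}(C^{-1})_{pq}\;E(\Sigma,\varphi_p)\otimes E(\Sigma_q,\omega).
\end{equation}

Brown and Dupont \cite{BD1} proved this on the projective line, where the coefficients are iterated integrals between tangential basepoints. To see the difficulty in higher dimension, consider
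\[
\iint_\Sigma x^{s_1}y^{s_2}(1-x-y)^{s_3}(1-ux-vy)^{s_4}\,\frac{\dd x\wedge\dd y}{xy}
\]
over the chamber with a corner at the origin. Expanding under the integral sign produces integrals that diverge along two edges and at the corner. These have no evident motivic meaning. One can instead replace $\Sigma$ by a compact twisted cycle, but this introduces denominators such as $e^{\tipi s_1}-1$, which cannot be reduced modulo $\tipi$.

\subsection{Approach and results}
We use the idea of Dupont, Panzer and Pym \cite{DPP} that discarding a logarithmic divergence is a pullback along a \emph{virtual morphism} from the boundary. With these pullbacks in place of the usual restriction maps, a divergent form of top degree becomes a relative cocycle. We carry this out with algebraic forms, so that the cocycle defines a motivic period.

Let $X$ be a smooth quasi-projective variety with a simple normal crossing divisor $D=\bigcup_iD_i$, and let $f_1,\dots,f_N$ be units on $X\setminus D$. Put $\alpha_i=\sum_bs_b\ord_{D_i}f_b$. Let $\Sigma$ be a cycle in the sense of Definition \ref{def:cycle}, for instance a bounded real chamber. Let $\omega$ be a form of top degree whose poles lie on components with $\alpha_i\ne0$.

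\begin{theorem}\label{thm:main}\leavevmode
\begin{enumerate}
\item The expansion of $E(\Sigma,\omega)$ at $s=0$ has a canonical lift $E^\mot(\Sigma,\omega)$ whose coefficients are motivic periods.
\item For any basis $(\varphi_p)$ of twisted cohomology, there are series $E^\dr_p(\omega)$ of de Rham periods, independent of $\Sigma$, such that
\[
\Delta E^\mot(\Sigma,\omega)=\sum_pE^\mot(\Sigma,\varphi_p)\otimes E^\dr_p(\omega).
\]
\item If $(X,D)$ has genus zero, the $\varphi_p$ are logarithmic and $C$ is invertible, then the lifts satisfy \eqref{eq:conj}.
\item For a real hyperplane arrangement, the bounded chambers and their canonical forms satisfy the hypotheses of \textup{(3)}, and the coefficients of the lifts are motivic multiple polylogarithms. Hence the conjecture holds for every such arrangement.
\end{enumerate}
\end{theorem}

These are Theorems \ref{thm:expansion}, \ref{thm:coaction}, \ref{thm:genus-zero} and \ref{thm:arrangements}. Part (4) covers the Euler integrals of ${}_{p+1}F_p$, of Appell's $F_1,F_2,F_3$, of Lauricella's $F_A,F_B,F_D$, and the genus zero string integrals.

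\subsubsection{Expansion over faces}
When $\omega$ has simple poles, the lift is
\begin{equation}\label{eq:faces}
E^\mot(\Sigma,\omega)=\sum_I\frac{1}{\prod_{i\in I}\alpha_i}\int^\mot_{\Sigma_I}f_I^s\,\Res_I\omega .
\end{equation}
Here $\Sigma_I$ is the face of $\Sigma$ over $\bigcap_{i\in I}D_i$, and $f_I^s$ is the virtual restriction of $f^s$. The symbol $\int^\mot$ is a motivic regularized integral, applied separately to each Taylor coefficient. No inverse power of $\tipi$ occurs.

\subsubsection{Resummation}
The right side of \eqref{eq:faces} comes from a map of complexes. Up to the factors $\alpha_i$, this map inverts the natural map from relative twisted cohomology to twisted cohomology. The latter is Galois equivariant, and part (2) follows.

\subsubsection{The second factor}
Every term of \eqref{eq:faces} lies in the step $F^1$ of the Hodge filtration, except for the constant terms at the vertices. These add up to an intersection number, which explains the matrix $C$.

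\subsection{Limitations and future work}
We work with periods of Betti and de Rham realizations, as in \cite{Br2}. The coaction is not known to be well defined on polylogarithms regarded as numbers, so \eqref{eq:conj} has to be read for their motivic versions. For hyperplane arrangements we prove that a suitable polylogarithmic expression exists. For other geometries we do not prove this, and a polylogarithmic evaluation found by other means may be substituted in \eqref{eq:conj} only if it holds motivically. Part (2) applies to Feynman integrals with any number of loops (Example \ref{ex:feynman}), but we do not identify its second factor with cut diagrams. The diagrammatic conjecture of \cite{ABDG} is thus left for future work.

\subsection{Relation to other work}
The closest earlier result is \cite{BD1}. It treats Lauricella's $F_D$, and also ${}_2F_1$, by comparing a termwise lift with a global one; we follow that plan. Generalized hypergeometric functions were studied by Kamlesh \cite{Ka}. For genus zero configuration spaces, see Britto--Mizera--Rodriguez--Schlotterer \cite{BMRS}. Motivic coactions for one-loop Feynman integrals were obtained by Tapu\v{s}kovi\'c \cite{Ta} and Mounoud \cite{Mo}. For recent related work in physics, see \cite{MPR,CDD}. We know of no earlier proof of \eqref{eq:conj} for general arrangements of dimension at least two.

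Several ingredients are borrowed. Virtual restriction and the regularized integral come from \cite{DPP}. Encoding $f^s$ by a logarithm sheaf goes back to Beilinson and Deligne. We also recall that a theory of motivic Mellin transforms was announced in talks by Brown, Dupont, Fres\'an and Tapu\v{s}kovi\'c. We have not seen a written account, and it may overlap with part (2). Subtraction formulas resembling \eqref{eq:faces} appear for $\mathcal M_{0,n}$ in \cite{BD2}, and the map behind \eqref{eq:faces} is an algebraic relative of the regularization used in \cite{Ma}. Reduction modulo $\tipi$ is Brown's de Rham projection \cite{Br2}, and the notion of genus is from \cite{BD3}. The induction in Lemma \ref{lem:polylog} is a sheaf version of integration along a fibration \cite{Br1}; for periods of arrangements, see also Tosi \cite{To}.

\subsection*{Conventions and notation}
Varieties are defined over a subfield $k\subset\CC$. We write $s=(s_1,\dots,s_N)$, and $\sR$ for the local ring of $k[s]$ at the origin. For a $k$-vector space $A$ we put $A\{s\}=A[[s]]\otimes_{k[s]}k(s)$. Linear maps act coefficientwise, and tensor products of series are taken in $(A\otimes_kA')\{s\}$. An identity in $A\{s\}$ gives one in $A((\epsilon))$ on setting $s=c\epsilon$, for any $c\in k^N$ at which the denominators do not vanish identically.

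\section{Motivic periods and sheaves of logarithms}

\subsection{Motivic periods}
Let $\cH$ be the Tannakian category of triples $M=(M_B,M_\dR,c)$. Here $M_B$ is a rational mixed Hodge structure, $M_\dR$ is a $k$-vector space with weight and Hodge filtrations, and $c$ is a bifiltered isomorphism between their complexifications. We also allow ind-objects.

The ring $\cP^\mot$ of \defn{motivic periods} \cite{Br2} is spanned over $k$ by symbols $[M,\sigma,x]$, bilinear in $\sigma\in M_B^\vee$ and $x\in M_\dR$. They satisfy $[M,\sigma\circ u,x]=[M',\sigma,ux]$ for every morphism $u\colon M\to M'$. The period of $[M,\sigma,x]$ is $\per[M,\sigma,x]=\sigma(cx)$.

Let $G$ be the group scheme of tensor automorphisms of $M\mapsto M_\dR$ that act trivially on $\QQ(1)_\dR$, and put $\cP^\dr=\cO(G)$. The action $g[M,\sigma,x]=[M,\sigma,gx]$ defines the coaction
\[
\Delta\colon\cP^\mot\to\cP^\mot\otimes_k\cP^\dr .
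\]

\begin{example}\label{ex:mpl}
Let $S\subset k$ be finite, and let $x,y$ be points or tangential basepoints of $\AF^1\setminus S$ over $k$. The ring $\cO({}_x\Pi_y)$ of functions on the unipotent path torsor is an ind-object of $\cH$ \cite{De}. Pairing a path with a word in the forms $\dd z/(z-a)$, $a\in S$, gives a \defn{motivic multiple polylogarithm}. These generate a $k$-algebra $\cP^{\mathrm{Li}}\subset\cP^\mot$, on which $\Delta$ is given by Goncharov's formula \cite{Go,Br2}.

Let $\cT\subset\cH$ be generated by the finite-dimensional subobjects of all the $\cO({}_x\Pi_y)$ under sums, tensor products and subquotients. We do not take duals. Every motivic period of an object of $\cT$ lies in $\cP^{\mathrm{Li}}$.
\end{example}

\subsection{Reduction modulo $\tipi$}
Let $\cH^+$ consist of the objects $M$ with two properties: every Hodge type $(p,q)$ of $M$ is $(0,0)$ or has $p,q\ge1$; and $W_0M$ is a sum of unit objects. This subcategory is stable under sums, tensor products and subquotients. Let $\cP^+\subset\cP^\mot$ be its ring of periods.

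For $M\in\cH^+$ we have a functorial splitting $M_\dR=W_0\oplus F^1$. Writing $x_0$ for the component of $x$ in $W_0$, we get homomorphisms
\[
\nu\colon\cP^+\to k,\quad\nu[M,\sigma,x]=\sigma(cx_0),\qquad\red=(\nu\otimes1)\Delta\colon\cP^+\to\cP^\dr .
\]
The map $\red$ kills the motivic $\tipi$. It sends each motivic polylogarithm to the de Rham version that appears in the second factor of Goncharov's formula \cite{Br2}. It is therefore the reduction implicit in \eqref{eq:conj}.

\subsection{Sheaves of logarithms}\label{sec:sheaves}
Let $X$ be smooth and quasi-projective of dimension $n$. Let $D=\bigcup D_i$ be a simple normal crossing divisor, and $j\colon U\to X$ the inclusion of its complement. We use the following standard facts.
\begin{itemize}
\item[(H1)] Mixed Hodge modules whose bifiltered $\mathscr D$-modules are defined over $k$ have the six operations, compatibly with those on sheaves. The lisse objects are admissible variations, and cohomology groups are objects of $\cH$ \cite{Sa1,Sa2}.
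\item[(H2)] Let $\sW$ be such a variation on $U$, with unipotent monodromy at infinity and Deligne extension $\overline W$. The de Rham realization of $H^\bullet(X,j_!\sW)$ is computed by $\Omega^\bullet_X(\log D)(-D)\otimes\overline W$. On a normal crossing compactification of $X$, it is computed by the same complex with logarithmic poles at infinity. The Hodge filtration is induced by the subsheaves $\Omega^q(\log)(-D)\otimes F^{p-q}\overline W$ there \cite{EV}, \cite[\S3]{Sa1}.
\end{itemize}

Fix units $f_1,\dots,f_N$ on $U$. The \defn{sheaf of logarithms} $\sV$ is the following ind-variation on $U$. Its connection is $\cO_U[\ell_1,\dots,\ell_N]$ with $\dd\ell_b=\dd f_b/f_b$. Its rational structure is generated by the flat sections $(\ell_b-\log f_b)/\tipi$. Monomials of degree $\le p$ span $W_{2p}$, and those of degree $\ge p$ span $F^p$. Thus $\sV$ is a union of tensor constructions on Kummer variations. We put
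\[
M=H^n(X,j_!\sV).
\]

Dually, let $\sL_w$ be the variation $\cO_U[s]/(s)^{w+1}$ with connection
\[
\nabla=\dd+\theta,\qquad\theta=\sum_bs_b\,\dd f_b/f_b .
\]
Its rational structure is $f^{-s}\QQ[\tipi s]$, and each $s_b$ has type $(-1,-1)$. From these descriptions we read off morphisms of variations
\begin{equation}\label{eq:morphisms}
s_b\colon\sL_w(1)\to\sL_w,\qquad\kappa_a\colon\sL_w\to\sV(|a|)\quad(a\in\mathbb N^N,\ |a|\le w),
\end{equation}
where $\kappa_a(g)$ is the coefficient of $s^a$ in $e^{s\cdot\ell}g$.

\section{Motivic regularized integrals}

\subsection{Cycles and scales}

\begin{definition}\label{def:cycle}
A \defn{cycle} in $(X,D)$ consists of a compact oriented $n$-manifold with corners $\Sigma$, a smooth map $\phi\colon\Sigma\to X(\CC)$, and a continuous branch of each $\log f_b$ on the interior of $\Sigma$. We require the following.
\begin{enumerate}
\item If a point $x\in\Sigma$ has boundary coordinates $r_1,\dots,r_d$, then exactly $d$ components of $D$ pass through $\phi(x)$. Their local equations pull back to $r_1,\dots,r_d$, up to nowhere vanishing smooth factors.
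\item On some Zariski neighbourhood of $\phi(\Sigma)$ there are regular functions $z_i$ with $\operatorname{div}z_i=m_iD_i$, $m_i>0$, and $\phi^*z_i\ge0$.
\end{enumerate}
We call such a family $(z_i)$ a \defn{scale}.
\end{definition}

The branches define a flat functional $\phi^*\sV\to\QQ$ on the interior of $\Sigma$. Together with the fundamental class, it gives an element of $M_B^\vee$, which we also denote by $\Sigma$.

\begin{example}\label{ex:real}
Suppose that the data are defined over $k\cap\RR$. Let $\Gamma$ be an oriented component of $U(\RR)$ with compact closure in $X(\RR)$. Cutting $X(\RR)$ along $D$ turns $\Gamma$ into a component $\Sigma$ of the real Kato--Nakayama space \cite[\S8.3]{DPP}, and (1) holds.

For (2), embed $X$ in a projective space and delete the quadric $\sum x_a^2=0$. The result is quasi-affine, so the ideal of $D_i$ is generated by finitely many global functions. Let $z_i$ be the sum of their squares. Then $\operatorname{div}z_i=2D_i+A_i$, where $A_i$ has no real points. Deleting the $A_i$ gives a scale.
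\end{example}

For the rest of this section we fix a scale and shrink $X$ so that it is defined everywhere. Order the components of $D$. For $I=\{i_1<\dots<i_d\}$ put $D_I=\bigcap_{i\in I}D_i$ and $\Sigma_I=\phi^{-1}(D_I)$. The functions $t_i=(\phi^*z_i)^{1/m_i}$ are boundary defining functions on $\Sigma$. We orient $\Sigma_I$ so that $\dd t_{i_1}\wedge\dots\wedge\dd t_{i_d}$, followed by the orientation of $\Sigma_I$, is that of $\Sigma$.

We need three results from \cite[\S\S6.3, 7.2--7.4]{DPP}.
\begin{itemize}
\item[(R1)] The forms on $\Sigma_I$ that are polynomials in $\log t_l$ and $\dd t_l/t_l$, $l\notin I$, with smooth forms as coefficients, give a soft resolution $\sA^{\log}_{\Sigma_I}$ of the constant sheaf.
\item[(R2)] The $t_i$ determine compatible virtual morphisms $\Sigma_{I\cup i}\to\Sigma_I$. Pullback along them is restriction with $\log t_i$ and $\dd t_i/t_i$ set to zero.
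\item[(R3)] These forms have a regularized integral. It equals the ordinary integral when that converges absolutely, and it satisfies Stokes' formula for the pullbacks in (R2).
\end{itemize}

\subsection{The virtual relative complex}
Adjoin formal logarithms $\lambda_i=\frac1{m_i}\log z_i$, and put
\[
\mu_b=\ell_b-\sum_i(\ord_{D_i}f_b)\,\lambda_i .
\]
A positive integer multiple of $\mu_b$ is the logarithm of a unit on $X$. The variables $\mu_b$ and $\lambda_l$, $l\notin I$, therefore define a sheaf of logarithms $\sV_I$ on the open stratum of $D_I$. Its logarithmic de Rham complex is
\[
\sA_I=\Omega^\bullet_{D_I}(\log)[\mu_b,\lambda_l: l\notin I],
\]
with poles along the other components of $D$. Put $M_I=H^{n-|I|}(D_I,j_!\sV_I)$, where $j$ again denotes the inclusion of the open stratum. We have $\sV\subset\sV_\varnothing$, and hence a morphism $M\to M_\varnothing$.

For $i\notin I$, write a local section of $\sA_I$ as $\eta=\eta'+\dd\lambda_i\wedge\eta''$, where $\eta'$ and $\eta''$ have no pole along $D_i$. Define the \defn{virtual restriction} and the \defn{residue} by
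\[
\rho_i\eta=\eta'|_{D_{I\cup i},\,\lambda_i=0},\qquad R_i\eta=\eta''|_{D_{I\cup i},\,\lambda_i=0}.
\]
These do not depend on the decomposition, because $\dd\lambda_i$ has residue one on $D_i$. The $\rho_i$ are commuting maps of differential graded algebras. Let $e_i$ be symbols of degree one that anticommute with each other and with odd operators, and put $e_I=e_{i_1}\cdots e_{i_d}$. The \defn{virtual relative complex} is
\[
\sC=\bigoplus_Ie_I\sA_I,\qquad\delta=\dd+\sum_ie_i\rho_i .
\]

\begin{lemma}\label{lem:virtual}
The inclusion $\sA_\varnothing(-D)\to\sC$ is a quasi-isomorphism. Hence $\HH^n(X,\sC)=(M_\varnothing)_\dR$.
\end{lemma}

\begin{proof}
The terms of $\sA_\varnothing$ are locally free. So $\sA_\varnothing(-D)$ is resolved by the inclusion--exclusion complex of the quotients $\sA_\varnothing\otimes\cO_{D_I}$. The forms $\dd\lambda_i$, $i\in I$, split the residue sequence on $D_I$, which gives
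\[
\sA_\varnothing\otimes\cO_{D_I}=\sA_I[\lambda_i,\dd\lambda_i:i\in I].
\]
Setting the new variables to zero is a homotopy equivalence onto $\sA_I$, with homotopy $\lambda^w\dd\lambda\mapsto\lambda^{w+1}/(w+1)$ in each variable. It carries the restriction maps to the $\rho_i$. The last assertion follows from (H2).
\end{proof}

\subsection{The integral}
A global section $\eta$ of $\sA_\varnothing^n$ is a cocycle of $\sC$ for degree reasons, whatever its residues are.

\begin{definition}
The \defn{motivic regularized integral} of $\eta$ is
\[
\int^\mot_\Sigma\eta=[M_\varnothing,\Sigma,\eta]\in\cP^\mot .
\]
The same construction on $D_I$ defines $\int^\mot_{\Sigma_I}$ on forms of top degree in $\sA_I$.
\end{definition}

\begin{proposition}\label{prop:integral}\leavevmode
\begin{enumerate}
\item The period of $\int^\mot_\Sigma\eta$ is the regularized integral of $\phi^*\eta$.
\item Up to sign, multiplication by $e_I$ is the de Rham realization of a morphism $M_I\to M_\varnothing$. If $\eta\in\sA_I$ has top degree, then $[M_\varnothing,\Sigma,e_I\eta]=\int^\mot_{\Sigma_I}\eta$.
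\end{enumerate}
\end{proposition}

\begin{proof}
(1) Form the complex $\sC_\Sigma=\bigoplus e_I\sA^{\log}_{\Sigma_I}$ using (R2). By (R1), it is a soft resolution of the extension by zero of the constant sheaf on the interior. Consider the sum of the regularized integrals over the faces. By (R3), it kills coboundaries, and it is the usual integral on forms supported in the interior. It therefore computes the pairing with the fundamental class. Pullback by $\phi$, with $\lambda_i\mapsto\log t_i$ and $\ell_b\mapsto\log f_b$, is a map of resolutions $\phi^{-1}\sC^{\mathrm{an}}\to\sC_\Sigma$. It lies over the functional that defines the class $\Sigma$. This proves (1).

(2) By induction we may take $I=\{i\}$. The polynomials not involving $\lambda_i$ form a subsheaf $\sV'\subset\sV_\varnothing$. It extends across the open stratum of $D_i$, where it restricts to $\sV_I$. The connecting map of the resulting short exact sequence, followed by $\sV'\subset\sV_\varnothing$, is a morphism $\partial\colon M_I\to M_\varnothing$.

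In de Rham cohomology, $\partial$ is computed as follows. Lift a section $\xi$ that vanishes along the other components to a form $\tilde\xi$ that also vanishes along them, has no pole on $D_i$, and does not involve $\lambda_i$. Then apply $\dd$. Since $\delta\tilde\xi=\dd\tilde\xi+e_i\xi$, we find $\partial=-e_i$. On the Betti side, the transpose of $\partial$ sends $\Sigma$ to its boundary over $D_i$. With our orientations this is $-\Sigma_I$, and the two signs cancel.
\end{proof}

\section{Laurent expansions and their coaction}

\subsection{Twisted cohomology}
We return to the original $X$. Call $D_i$ \defn{twisted} if $\alpha_i=\sum_bs_b\ord_{D_i}f_b$ is nonzero. Write $D=D^\tw+D^0$ accordingly, and let $\alpha$ be the product of the nonzero $\alpha_i$. Consider the complexes
\[
K_!=\Omega_X^\bullet(\log D)(-D)\otimes_k\sR\ \subset\ K=\Omega_X^\bullet(\log D)(-D^0)\otimes_k\sR
\]
with differential $\nabla$. Their hypercohomology groups in degree $n$ are related by a map $\can\colon H_!\to H$.

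\begin{lemma}\label{lem:twisted}\leavevmode
\begin{enumerate}
\item The inclusion $K\to K(*D^\tw)$ is a quasi-isomorphism.
\item We have $\alpha H\subset\can(H_!)$.
\item The $\sR$-modules $H_!$ and $H$ are finitely generated. For any $k$-algebra $A$, the group $G(A)$ acts $A[[s]]$-linearly on $H_!\otimes_\sR A[[s]]$ and $H\otimes_\sR A[[s]]$. These actions commute with $\can$, and with the maps to $M_\dR\otimes A$ induced by the $\kappa_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Z=\sum p_lD_l$, put $K_Z=\Omega^\bullet_X(\log D)(Z)\otimes\sR$. Let $z$ be a local equation of $D_i$. Contraction $\iota$ with $z\partial_z$ is well defined on $K_Z/K_{Z-D_i}$, and Cartan's formula gives
\[
\nabla\iota+\iota\nabla=\alpha_i-p_i .
\]
For $p_i>0$ this is a unit of $\sR$, which proves (1). For $p_i=0$, the hypercohomology of the quotient is killed by $\alpha_i$. Passing from $K_!$ to $K$ one twisted component at a time proves (2).

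For (3), compactify $X$ with a normal crossing boundary. By the proof of (1), we may use logarithmic forms on the compactification. So the hypercohomology of $K_!$ and of $K$ is computed by bounded complexes of finite free $\sR$-modules, compatibly with reduction modulo $(s)^{w+1}$. By (1) and (H2), these reductions compute the de Rham realizations of
\[
H^n(X,j_!\sL_w)\qquad\text{and}\qquad H^n(X\setminus D^\tw,j_!\sL_w).
\]
By the Artin--Rees lemma, the two modules in (3) are the inverse limits of these realizations tensored with $A$. Hence $G(A)$ acts on them. The map $\can$ comes from restriction to $X\setminus D^\tw$, and $s_b$ and $\kappa_a$ come from \eqref{eq:morphisms}. All are morphisms in $\cH$ up to Tate twist, and $G$ acts trivially on $\QQ(1)_\dR$.
\end{proof}

By (1), $H\otimes k(s)$ is the usual twisted de Rham cohomology of $X\setminus D^\tw$ relative to $D^0$. Every $n$-form on $X$ with poles on $D^\tw$ has a class in $H$.

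\subsection{Expansion over faces}
Let $\Sigma$ be a cycle, and restrict to a neighbourhood that carries a scale. Write $\rho_I$ for the composite of the $\rho_i$, $i\in I$. Put
\[
f_I^s=\rho_I(e^{s\cdot\ell}),\qquad\Res_I=R_{i_d}\cdots R_{i_1},\qquad\alpha_I=\prod_{i\in I}\alpha_i .
\]
For a local section $\omega$ of $K$, define
\[
J\omega=\sum_I\alpha_I^{-1}\,e_I\,f_I^s\,\Res_I\omega\ \in\ \alpha^{-1}\sC[[s]],
\]
where $I$ runs over the sets of twisted components.

\begin{proposition}\label{prop:chain}
The map $J$ is an $\sR$-linear map of complexes. On $K_!$ it is multiplication by $e^{s\cdot\ell}$.
\end{proposition}

\begin{proof}
Equip $\Omega^\bullet_{D_I}(\log)\otimes k(s)$ with $\nabla=\dd+\rho_I(\theta)$. Multiplication by $f_I^s$ on the summand $e_I$ intertwines $\nabla+\sum e_i\rho_i$ with $\delta$. So we may omit the factors $f^s_I$.

The residue of $\theta$ along $D_i$ is $\alpha_i$. From the decomposition $\eta=\eta'+\dd\lambda_i\wedge\eta''$ we obtain
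\[
\nabla R_i+R_i\nabla=\alpha_i\rho_i,\qquad\nabla\rho_i=\rho_i\nabla .
\]
For $i\ne l$ we also have $R_iR_l=-R_lR_i$ and $R_i\rho_l=\rho_lR_i$. Hence the even operators $T_i=\alpha_i^{-1}e_iR_i$, for twisted $i$, commute with each other. They commute with $e_l\rho_l$ for $l\ne i$, and they satisfy $[\nabla,T_i]=-e_i\rho_i$. The map in question is $T=\prod(1+T_i)$. Since $e_i^2=0$,
\[
[\nabla,T]=-\sum_{i\text{ twisted}}e_i\rho_i\prod_{l\ne i}(1+T_l)=-\sum_{i\text{ twisted}}e_i\rho_i\,T .
\]
For untwisted $i$ we have $\rho_iT=0$ on $K$. Thus $(\nabla+\sum_ie_i\rho_i)T=T\nabla$, as required. All residues vanish on $K_!$, which gives the last assertion.
\end{proof}

\begin{definition}
For $\omega\in H$, the \defn{motivic Euler integral} is
\[
E^\mot(\Sigma,\omega)=[M_\varnothing,\Sigma,J\omega]\in\alpha^{-1}\cP^\mot[[s]],
\]
where the bracket is applied coefficientwise. We extend it linearly to $H\otimes k(s)$.
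\end{definition}

For $\tilde\omega\in H_!$, Proposition \ref{prop:chain} gives
\begin{equation}\label{eq:convergent}
E^\mot(\Sigma,\can\tilde\omega)=\sum_as^a\,[M,\Sigma,\kappa_a\tilde\omega].
\end{equation}
If $\tilde\omega$ is a form without poles, the right side just lifts the convergent integrals $\int_\Sigma\log^a(f)\,\tilde\omega/a!$ one by one.

We also recall what $E(\Sigma,\omega)$ means. Insert the factor $t^\sigma=\prod t_i^{\sigma_i}$, taken over the twisted components. The integral converges for $\operatorname{Re}\sigma_i\gg0$. Taylor expansion in the $t_i$ continues it meromorphically in $(s,\sigma)$. Near the origin it has only simple poles, along $\sigma_i+\alpha_i=0$. We then set $\sigma=0$. If the original integral converges for $s$ in an open set, this is its analytic continuation.

\begin{theorem}\label{thm:expansion}
The map $E^\mot(\Sigma,-)$ is the unique $\sR$-linear map $H\to\cP^\mot\{s\}$ satisfying \eqref{eq:convergent}. It is independent of the scale, and unchanged if $X$ is shrunk around $\phi(\Sigma)$. If $\omega$ is an $n$-form with poles on $D^\tw$, then $\per E^\mot(\Sigma,\omega)$ is the expansion of $E(\Sigma,\omega)$ at $s=0$. If the poles are simple, then \eqref{eq:faces} holds.
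\end{theorem}

\begin{proof}
Uniqueness follows from Lemma \ref{lem:twisted}(2). The right side of \eqref{eq:convergent} does not involve the scale and is compatible with shrinking $X$, which gives the second claim. Formula \eqref{eq:faces} is Proposition \ref{prop:integral}(2).

It remains to compute the period. Let $\sB$ be the complex of forms on $\Sigma$, with coefficients in $\sR$ and differential $\nabla$, that have poles of finite order on the twisted facets and pull back to zero on the others. Let $\sB_!\subset\sB$ consist of the smooth forms that pull back to zero on every facet. These are complexes of fine sheaves. They receive pullback maps from $K(*D^\tw)$ and $K_!$ respectively.

The recipe above defines $E(\Sigma,\eta)$ for all global sections $\eta$ of $\sB^n$. For $\operatorname{Re}\sigma_i\gg0$, Stokes' formula gives
\[
\int_\Sigma f^st^\sigma\,\nabla\beta=-\sum_i\sigma_i\int_\Sigma f^st^\sigma\,\frac{\dd t_i}{t_i}\wedge\beta .
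\]
The continuation of the right side vanishes at $\sigma=0$ for generic $s$. So $E(\Sigma,-)$ induces an $\sR$-linear map on $H$.

By Lemma \ref{lem:twisted}(2), it suffices to compare this map with $\per E^\mot(\Sigma,-)$ on a class coming from $H_!$. The pullback of such a class is represented by a smooth form $\psi\in\sB_!^n(\Sigma)$. Then $\int_\Sigma f^s\psi$ converges near $s=0$ and may be expanded under the integral sign. On the other hand, multiplication by $f^s$ is a map of complexes $\sB_!\to\sC_\Sigma[[s]]$, compatible with $J$ on $K_!$. By the proof of Proposition \ref{prop:integral}(1) and by (R3), the period of $E^\mot$ is the same series of convergent integrals.
\end{proof}

\subsection{The coaction}
Let $\varphi_1,\dots,\varphi_r$ be a basis of $H\otimes k(s)$. Let $g\in G(\cP^\dr)$ be the universal point. By Lemma \ref{lem:twisted}(3), for each $\omega\in H\otimes k(s)$ there are unique series $E_p^\dr(\omega)\in\cP^\dr\{s\}$ such that
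\[
g\omega=\sum_p\varphi_p\otimes E_p^\dr(\omega).
\]

\begin{theorem}\label{thm:coaction}
For every cycle $\Sigma$, the coefficientwise coaction is
\[
\Delta E^\mot(\Sigma,\omega)=\sum_pE^\mot(\Sigma,\varphi_p)\otimes E_p^\dr(\omega).
\]
\end{theorem}

\begin{proof}
The right side is the value at $g\omega$ of the $\cP^\dr[[s]]$-linear extension of $E^\mot(\Sigma,-)$. Both sides are $k(s)$-linear in $\omega$. By Lemma \ref{lem:twisted}(2), we may therefore assume that $\omega=\can\tilde\omega$. Using \eqref{eq:convergent} and Lemma \ref{lem:twisted}(3), we get
\[
\Delta E^\mot(\Sigma,\omega)=\sum_as^a[M,\Sigma,g\kappa_a\tilde\omega]=\sum_as^a[M,\Sigma,\kappa_ag\tilde\omega]=E^\mot(\Sigma,g\omega).\qedhere
\]
\end{proof}

\section{Positive geometries}

\subsection{Genus zero and vertices}
We say that $(X,D)$ has \defn{genus zero} if $H^n(X,D)\in\cH^+$. For proper $X$, this is the condition of \cite{BD3}, up to a finite extension of $k$. The spectral sequence with terms $H^{n-|I|}(D_I)$ shows that it holds whenever the positive-dimensional strata have geometric genus zero and the zero-dimensional strata are $k$-points.

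Call $\omega\in\Gamma(X,\Omega^n(D^\tw))$ \defn{logarithmic} if it also has at most simple poles on the boundary of a normal crossing compactification of $U$. For a point $v\in D_I$ with $|I|=n$, put $\alpha_v=\alpha_I$. Let $\Res_v\omega$ be the value of $\Res_I\omega$ at $v$, and let $\varepsilon_v(\Sigma)$ be the signed number of points of $\Sigma_I$ over $v$. Define
\[
C(\Sigma,\omega)=\sum_{v:\ \alpha_v\ne0}\frac{\varepsilon_v(\Sigma)\Res_v\omega}{\alpha_v}.
\]

Suppose that $X$ is proper and $D^0$ is empty. The canonical form $\Omega(\Sigma)$ is then the logarithmic form with $\Res_v\Omega(\Sigma)=\varepsilon_v(\Sigma)$ for all $v$ \cite{ABL,BD3}. Therefore
\begin{equation}\label{eq:intersection}
C(\Sigma,\omega)=\sum_v\frac{\Res_v\Omega(\Sigma)\,\Res_v\omega}{\alpha_v}=\langle\Omega(\Sigma),\omega\rangle .
\end{equation}
The second equality is the residue formula for twisted intersection numbers \cite{Ma,Mi}. We normalize them so that the form in the beta integral has self-intersection $1/s_0+1/s_1$.

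\begin{proposition}\label{prop:vertices}
Suppose that $(X,D)$ has genus zero. Then $E^\mot(\Sigma,\omega)\in\cP^+\{s\}$ for all $\omega\in H$. If $\omega$ is logarithmic, then $\nu E^\mot(\Sigma,\omega)=C(\Sigma,\omega)$.
\end{proposition}

\begin{proof}
The quotient $\sV/\QQ$ is filtered by sheaves $\QQ(-p)$ with $p\ge1$. So every Hodge type of $H^n(X,j_!(\sV/\QQ))$ has both entries at least one. The exact sequence
\[
H^n(X,D)\to M\to H^n(X,j_!(\sV/\QQ))
\]
shows that $M\in\cH^+$. The first claim now follows from \eqref{eq:convergent}.

Let $\omega$ be logarithmic. Restrict to a neighbourhood that carries a scale, and choose a normal crossing compactification of it. Extend $\sC$ by allowing logarithmic poles at infinity. Filter it by the sum of the form degree and the degree in $\lambda,\mu$, giving the $e_i$ degree zero. The proof of Lemma \ref{lem:virtual} applies on the compactification, and its homotopies preserve this filtration. By (H2), the filtration therefore induces the Hodge filtration on $(M_\varnothing)_\dR$.

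Each term $e_If_I^s\Res_I\omega$ of $J\omega$ is a series of global cocycles of the extended complex. Its coefficients lie in $F^1$, except for the constant coefficient when $|I|=n$. That coefficient comes from $H^0(D_I,\QQ)$, so it lies in $W_0$ by Proposition \ref{prop:integral}(2). Thus the coefficient of $s^a$ in $\alpha J\omega$ has the form $y_0+y_1$, with $y_0\in W_0$ and $y_1\in F^1$. Moreover, the pairing of $\Sigma$ with $y_0$ is the coefficient of $s^a$ in $\alpha\,C(\Sigma,\omega)$.

Now write $\alpha\omega=\can\tilde\omega$. Decompose $\kappa_a\tilde\omega=x_0+x_1$ in $M_\dR=W_0\oplus F^1$. Its image in $M_\varnothing$ is $y_0+y_1$. All Hodge types of $M_\varnothing$ are non-negative, so $W_0\cap F^1=0$ there. Hence $x_0$ maps to $y_0$, and $\nu[M,\Sigma,\kappa_a\tilde\omega]$ is the pairing of $\Sigma$ with $y_0$.
\end{proof}

\subsection{The coaction formula}

\begin{theorem}\label{thm:genus-zero}
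Suppose that $(X,D)$ has genus zero. Let $\varphi_1,\dots,\varphi_r$ be logarithmic forms that give a basis of $H\otimes k(s)$. Let $\Sigma_1,\dots,\Sigma_r$ be cycles such that the matrix $C_{qp}=C(\Sigma_q,\varphi_p)$ is invertible. Then, for every cycle $\Sigma$ and every $\omega\in H\otimes k(s)$,
\[
\Delta E^\mot(\Sigma,\omega)=\sum_{p,q}(C^{-1})_{pq}\;E^\mot(\Sigma,\varphi_p)\otimes\red E^\mot(\Sigma_q,\omega).
\]
\end{theorem}

\begin{proof}
Apply $\nu\otimes1$ to Theorem \ref{thm:coaction} for the cycle $\Sigma_q$. By Proposition \ref{prop:vertices},
\[
\red E^\mot(\Sigma_q,\omega)=\sum_pC_{qp}\,E_p^\dr(\omega).
\]
Solve for $E_p^\dr(\omega)$, and substitute in Theorem \ref{thm:coaction} for the cycle $\Sigma$.
\end{proof}

The right side of \eqref{eq:conj} is invariant under a change of basis over $k(s)$. So the formula holds for all bases as soon as it holds for a logarithmic one.

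\section{Hyperplane arrangements}

\subsection{Polylogarithmic sheaves}
Call an admissible variation \defn{polylogarithmic} if it is an iterated extension of constant Tate objects and its fibres at $k$-points lie in the category $\cT$ of Example \ref{ex:mpl}. The fibres of $\sV$ are built from Kummer objects, so $\sV$ is a union of polylogarithmic variations.

\begin{lemma}\label{lem:polylog}
Let $j\colon U\to\AF^n$ be the complement of finitely many hyperplanes defined over $k$. If $\sW$ is polylogarithmic on $U$, then $H^n(\AF^n,j_!\sW)\in\cT$.
\end{lemma}

\begin{proof}
We may add hyperplanes. Indeed, a constructible sheaf on an affine variety of dimension $n-1$ has no cohomology in degree $n$, so the new cohomology group surjects onto the old one.

Suppose first that $n=1$, so that $U=\AF^1\setminus S$ with $S\ne\varnothing$. Fix $x\in U(k)$, and let $\sE$ be the ind-variation with fibres $\cO({}_x\Pi_y)$. By the theorem of Hain and Zucker \cite{HZ}, parallel transport is an injective morphism of variations $\sW\to\sE\otimes\sW_x$. Its de Rham component is defined over $k$, since the de Rham path torsor acts on unipotent connections over $k$ \cite{De}. The extension by zero of its cokernel has no nonzero global sections. Hence
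\[
H^1(\AF^1,j_!\sW)\hookrightarrow H^1(\AF^1,j_!\sE)\otimes\sW_x .
\]
The fundamental group of $U$ is free, so $H^1(U,\sE)=0$. It follows that $H^1(\AF^1,j_!\sE)$ is a quotient of $\bigoplus_{a\in S}(j_*\sE)_a$. Each summand is a subobject of the limit of $\sE$ at a tangential basepoint $\vec a$ over $a$. That limit is $\cO({}_x\Pi_{\vec a})$ \cite{De}. This proves the case $n=1$.

For $n>1$, let $\pi\colon\AF^n\to\AF^{n-1}$ be a coordinate projection. Each hyperplane is either vertical or the graph of an affine function. After adding hyperplanes, we may assume that there are $h\ge1$ graphs, and that any two of them meet only inside vertical hyperplanes. Let $j'\colon U'\to\AF^{n-1}$ be the complement of the images of the vertical hyperplanes. Then $U\to U'$ is a fibration whose fibre is a line with $h$ punctures.

Locally on $\CC^{n-1}$, the graphs stay in a fixed disc of the fibre. Outside this disc, $j_!\sW$ is locally constant along the fibres. Hence $R\pi_*j_!\sW$ commutes with base change, as it would for a proper map. We obtain
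\[
R\pi_*j_!\sW=j'_!\sW'[-1],
\]
where $\sW'$ is a variation on $U'$ whose fibres are the groups $H^1$ of the fibres of $\pi$. The functor $\sW\mapsto\sW'$ is exact and sends $\QQ(p)$ to the constant variation $\QQ(p)^{h-1}$. The fibres of $\sW'$ at $k$-points lie in $\cT$, by the case $n=1$. So $\sW'$ is polylogarithmic. By induction,
\[
H^n(\AF^n,j_!\sW)=H^{n-1}(\AF^{n-1},j'_!\sW')\in\cT.\qedhere
\]
\end{proof}

\subsection{Proof of the conjecture}
Let $l_0,\dots,l_N$ be pairwise non-proportional linear forms over $k\cap\RR$ with no common zero in $\PP^n$. Let $U$ be the complement of their hyperplanes, and put $f_b=l_b/l_0$. Let $X\to\PP^n$ be the blowup of all the flats, in order of increasing dimension \cite{DCP}.

The components of $D$ are indexed by the proper flats $F$. With $s_0=-s_1-\dots-s_N$, we have
\[
\alpha_F=\sum_{b:\ l_b|_F=0}s_b\ne0 .
\]
The strata are rational over $k$, so $(X,D)$ has genus zero. Every chamber of $U(\RR)$ gives a cycle, by Example \ref{ex:real}. Let $\Sigma_1,\dots,\Sigma_r$ be the bounded chambers, those whose closures miss $l_0=0$. We use the classical fact that $\dim H\otimes k(s)=r$ \cite{OT}.

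\begin{theorem}\label{thm:arrangements}
The canonical forms $\varphi_p=\Omega(\Sigma_p)$ give a basis of $H\otimes k(s)$, and their intersection matrix $C$ is invertible. For every chamber $\Sigma$ and every regular $n$-form $\omega$ on $U$, the coefficients of $\alpha E^\mot(\Sigma,\omega)$ lie in $\cP^{\mathrm{Li}}$. Goncharov's coaction, applied to these coefficients, is given by \eqref{eq:conj}.
\end{theorem}

\begin{proof}
We first show that the vectors $(\varepsilon_v(\Sigma_q))_v$ are linearly independent. A nonzero combination of bounded chambers has nonzero boundary along some hyperplane $F$. This boundary is a combination of bounded chambers of the induced arrangement in $F$. The strict transform of $F$ is the corresponding blowup for that arrangement. By induction on $n$, some iterated boundary is nonzero at a point $v$, as required.

By \eqref{eq:intersection},
\[
C_{qp}=\sum_v\varepsilon_v(\Sigma_q)\,\varepsilon_v(\Sigma_p)/\alpha_v .
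\]
The points $v$ that contribute involve only flats not contained in $l_0=0$. So $\alpha_v>0$ for these points when $s_1,\dots,s_N>0$. The matrix $C$ is then positive definite, and hence it is invertible over $k(s)$. By Proposition \ref{prop:vertices}, $C_{qp}$ is the value on $\varphi_p$ of the linear functional $\nu E^\mot(\Sigma_q,-)$. The $\varphi_p$ are therefore independent in $H\otimes k(s)$, and they form a basis. Theorem \ref{thm:genus-zero} now gives the coaction formula.

It remains to identify the coefficients. Choose signs so that each $\pm l_b$ is positive on the cone over the chamber $\Sigma$. The hyperplane $\sum\pm l_b=0$ misses the closure of this chamber. By Theorem \ref{thm:expansion}, we may delete its preimage from $X$. Then $X\to\AF^n$ is proper, and it is an isomorphism over the complement of an affine arrangement. Hence $M=H^n(\AF^n,j_!\sV)$. By Lemma \ref{lem:polylog}, this is an ind-object of $\cT$. By Lemma \ref{lem:twisted}(2) and \eqref{eq:convergent}, the coefficients of $\alpha E^\mot(\Sigma,\omega)$ are periods of $M$. They therefore lie in $\cP^{\mathrm{Li}}$.
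\end{proof}

The last paragraph of the proof applies to any normal crossing model that is proper over $\PP^n$ and an isomorphism over $U$.

\subsection{Examples}

\begin{example}
For the beta integral, take the scale $z_0=x$, $z_1=1-x$. Formula \eqref{eq:faces} reads
\[
E^\mot=\frac1{s_0}+\frac1{s_1}+\int^\mot_{[0,1]}x^{s_0}(1-x)^{s_1}\frac{\dd x}{x(1-x)} .
\]
Here $r=1$ and $C=1/s_0+1/s_1$, so we recover \eqref{eq:beta}.
\end{example}

\begin{example}
Consider the four lines $x$, $y$, $1-x-y$, $1-ux-vy$ from the introduction, with $0<u<1<v$. Together with the line at infinity, they already form a normal crossing divisor in $\PP^2$. The bounded chambers are a quadrilateral, a triangle on the lines $1,3,4$, and a triangle on the lines $2,3,4$. With $c_{ab}=1/(s_as_b)$, the vertex formula gives
\[
C=\begin{pmatrix}
c_{12}+c_{14}+c_{23}+c_{34}&-c_{14}-c_{34}&-c_{23}-c_{34}\\
-c_{14}-c_{34}&c_{13}+c_{14}+c_{34}&c_{34}\\
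-c_{23}-c_{34}&c_{34}&c_{23}+c_{24}+c_{34}
\end{pmatrix}.
\]
Let $P$ be the matrix with entries $E^\mot(\Sigma_q,\varphi_p)$. Then $\Delta P=P\otimes C^{-1}\red P$, to all orders in $s$.
\end{example}

\begin{example}\label{ex:feynman}
Take an $L$-loop Feynman integral with Euclidean kinematics, in dimension $d_0-2\epsilon$ with $d_0$ even. Up to a Gamma factor, it equals $\int f^\epsilon\omega$ over the simplex of Feynman parameters. Here $\omega$ is rational, and $f=\mathcal U^{L+1}/\mathcal F^L$ in terms of the Symanzik polynomials.

Resolve the union of the coordinate hyperplanes and $\mathcal U\mathcal F=0$. The simplex becomes a cycle, by Example \ref{ex:real}. Assume that $\epsilon$ regulates the integral, meaning that $\omega$ has no pole on an untwisted component that meets this cycle. Delete the other untwisted components. Theorem \ref{thm:coaction} then shows that the coaction on the whole $\epsilon$-expansion is a finite sum. Its first factors are the expansions of a basis of twisted cohomology, integrated over the same cycle. This requires no assumption on the geometry of $\mathcal U\mathcal F=0$.
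\end{example}

\end{document}
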